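# Balanced Ordering of Trotterization: Provable Reduction of Errors in Quantum Simulation of Electronic Structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** The error of a Trotter–Suzuki formula depends on the order in which the Hamiltonian terms are applied. For molecules, the existing ordering strategies are heuristic. The general worst-case bounds ignore the ordering and grow with 1-norms of the Hamiltonian coefficients.

In this paper, we prove that at every formula order the error is controlled by how evenly the ordering distributes the Hamiltonian among consecutive blocks of terms. One random shuffle, reused in every step, is sufficiently even. For any fixed Pauli Hamiltonian on $n$ qubits, and for all input states at once, it replaces the 1-norms by $\sqrt n$ times the corresponding 2-norms, plus a rate that is at most twice the spectral norm.

We first study a model on which the magnitude, depleteGroups and equaliseGroups orderings have a second-order error operator of norm $\Theta(n^9)$. The shuffle achieves $\tilde O(n^6)$, and every ordering incurs $\Omega(n^6)$. We then derive the general bounds. Finally, we treat Coulomb Hamiltonians on $N$ spin-orbitals in an arbitrary orbital basis. For growing molecules of bounded orbital density, the bound on the error operator falls from $O(N^6)$ to $\tilde O(N^3)$.

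## I. Introduction

Quantum algorithms for electronic structure obtain molecular energies by applying phase estimation to the evolution operator [1]. A simple way to implement this operator is a Trotter–Suzuki formula [2], which evolves under one Hamiltonian term at a time. The resulting error sets the number of steps, and hence the circuit length. It also depends on the sequence of the terms [3, 4], which can be changed without adding any exponentials.

Tranter, Love, Mintert, Wiebe and Coveney [5] compared ordering strategies on 44 molecular Hamiltonians. They took sorting by magnitude as a reference, and proposed the coloring-based depleteGroups and equaliseGroups strategies and a greedy minimization of the error operator norm. Of these, depleteGroups performed best, but none has a guarantee. Later work has tested further coloring heuristics [6] and simulated annealing with perturbative scores [7]. Liu et al. [8] obtained rigorous ordering-dependent bounds for geometrically local systems, together with an optimizer for translation-invariant chains. Molecular Hamiltonians generally lack this geometry.

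For densely interacting systems, the standard guarantee is the commutator bound of Childs et al. [9]. It is the same for all orderings and scales with 1-norms of the coefficients. Refinements keep partial sums inside some of the norms [9, 10], but leave these to be evaluated for a given ordering. Drawing a new permutation at each step also helps [11, 12], although the proven Trotter number remains at least linear in the 1-norm. Chen and Brandão [13] obtained 2-norm scaling either for typical input states or for Hamiltonians with Gaussian random coefficients. They also showed that the 1-norm bound can be attained for a fixed Hamiltonian and a worst-case input.

In this paper, we show that the ordering alone can produce 2-norm scaling, with no randomness in the Hamiltonian or the state. Let $\sigma$ be the 2-norm of the Pauli coefficients. Our main result, Theorem 3, states that with high probability a shuffled formula $S$ of order $p$ obeys

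$$\|S(t)-e^{-itH}\|=\tilde O\!\left(\sqrt n\,\sigma\,\big(\|H\|+\sqrt n\,\sigma\big)^p\,t^{p+1}\right).$$

For few-body Hamiltonians, both quantities in the inner bracket can be replaced by local ones.

The mechanism is the balancing of partial sums. This idea goes back to Steinitz and has been used to order data in stochastic gradient descent [14]. Our recursion over blocks is modeled on estimates from rough path theory [15]. Discrepancy has also been used in splitting methods in a different way, to vary the ordering of a fixed number of operators between steps [16].

Section II fixes notation and states the inequalities we use. Section III treats a case study in which the optimal error can be determined. Section IV derives the general ordering strategy, and Section V applies it to molecules.

## II. Product Formulas—Theoretical Background

Let $H=\sum_{j=1}^mH_j$ be a sum of $m\ge2$ Hermitian terms on $n$ qubits. A *stage* applies $e^{-i\alpha tH_j}$ for every $j$, in the chosen ordering or its reverse, with $|\alpha|\le1$. A formula $S(t)$ of order $p\ge1$ is a product of $\Upsilon$ stages whose coefficients $\alpha$ sum to one, such that $S(t)=e^{-itH}+O(t^{p+1})$. The Suzuki formulas have this form.

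The second-order formula consists of a forward and a backward stage with $\alpha=1/2$. It equals $e^{-itH}-it^3V+O(t^4)$, where the *error operator* [4] is

$$V=\sum_j\Big(\tfrac1{24}[H_j,[H_j,H_{>j}]]-\tfrac1{12}[H_{>j},[H_{>j},H_j]]\Big),\qquad H_{>j}=\sum_{l>j}H_l. \tag{1}$$

We measure errors in the spectral norm. If the error of one step is $\varepsilon<1$, the phase of $\langle\psi|S(t)|\psi\rangle$ gives the energy of any eigenstate $\psi$ to within $\arcsin(\varepsilon)/t$, modulo $2\pi/t$. Our bounds therefore cover the energy error computed in Ref. [5].

In a Pauli Hamiltonian, $H_j=h_jP_j$ for distinct non-identity Pauli strings $P_j$. We set $\lambda=\sum_j|h_j|$ and $\sigma^2=\sum_jh_j^2$, so that $\sigma\le\|H\|\le\lambda\le\sqrt m\,\sigma$.

To treat qubits and fermions together, fix $2n$ Pauli strings $G_a$, called *generators*. We call $H$ *$k$-local* if each $P_j$ is proportional to the product of a set $I_j$ of at most $k$ generators, and anticommutes with at most $k$ generators. For qubits, the generators are the single-qubit $X$ and $Z$ operators. For electrons they are the Majorana operators, and $k=4$ under both the Jordan–Wigner and Bravyi–Kitaev mappings. Define

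$$\lambda_{\rm loc}=\max_a\sum_{j:\,a\in I_j}|h_j|,\qquad \sigma_{\rm loc}^2=\max_a\sum_{j:\,a\in I_j}h_j^2 ,$$

and note that $\sigma^2\le2n\sigma_{\rm loc}^2$. For every ordering, the commutator bound [9] gives

$$\|S(t)-e^{-itH}\|=O\big(\lambda\,\lambda_{\rm loc}^p\,t^{p+1}\big). \tag{2}$$

Throughout, $p$, $\Upsilon$ and $k$ are fixed, and constants $C$ may depend on them. The notation $\tilde O$ hides powers of $\log(mn/\delta)$, where $\delta$ is a failure probability. The variables $\epsilon_j,\epsilon_j'$ are independent uniform signs. We use four standard tools.

1. *Matrix Khintchine inequality* [17]. For $D\times D$ matrices $Y_j$,
$$\mathbb E\Big\|\sum_j\epsilon_jY_j\Big\|^2\le C\log(2D)\max\Big\{\Big\|\sum_jY_jY_j^\dagger\Big\|,\Big\|\sum_jY_j^\dagger Y_j\Big\|\Big\}.$$

2. *Symmetrization and decoupling* [18]. For a seminorm $\nu$ and independent random matrices $Y_j$, we have $\mathbb E\,\nu(\sum_j(Y_j-\mathbb EY_j))^2\le4\,\mathbb E\,\nu(\sum_j\epsilon_jY_j)^2$. For fixed matrices $Y_{jl}$, we have $\mathbb E\|\sum_{j\ne l}\epsilon_j\epsilon_lY_{jl}\|\le4\,\mathbb E\|\sum_{j,l}\epsilon_j\epsilon_l'Y_{jl}\|$.

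3. *McDiarmid's inequality* [19]. If a function of independent variables changes by at most $c_j$ when variable $j$ changes, it exceeds its mean by $\tau$ with probability at most $\exp(-2\tau^2/\sum_jc_j^2)$.

4. *Bernstein's inequality* [20]. Let $F=\sum_af_a\Xi_a$, where the $\Xi_a$ are commuting Hermitian involutions and $-f\le f_a\le f$. If $O$ is a sum of operators that each commute with all but $\ell$ of the $\Xi_a$, then
$$\|[F,O]\|\le2\ell f\|O\|. \tag{3}$$
This is the classical derivative bound, applied to the matrix elements of $e^{isF}Oe^{-isF}$. These are bounded by $\|O\|$ and have frequencies of modulus at most $2\ell f$.

Before turning to general Hamiltonians, we use a test case to see how much an ordering can change.

## III. A Bipartite Model

The coloring strategies of Ref. [5] were motivated by molecular hydrogen, whose non-commuting terms form a complete bipartite graph. We consider a family with the same structure and arbitrary size.

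Take a qubit labeled $0$ and four copies of a bath. Each copy has $s\ge2$ registers of $w$ qubits, so $n=4sw+1$. Each copy carries $M=w^s$ monomials $\zeta_j$, formed from one $Z$ operator in each register. The terms are $c_jX_0\zeta_j$ for copies 1 and 2 (the X-set) and $c_jZ_0\zeta_j$ for copies 3 and 4 (the Z-set), with $1\le|c_j|\le1+1/M$. The model is $k$-local with $k=s+1$.

By Hoeffding's inequality and a union bound over the $2^{sw}$ basis states, the signs of the $c_j$ can be fixed so that $\|\sum_jc_j\zeta_j\|=O(\sqrt{wM})$ in each copy. This is the Kahane–Salem–Zygmund construction [21]. The choice of magnitudes changes these norms by at most one. Hence $\|H\|=O(\sqrt{wM})$, while $\lambda$ and $\lambda_{\rm loc}$ are $\Theta(M)$.

On a basis state of the baths, the terms become $x_jX_0$ and $y_lZ_0$ for real numbers $x_j,y_l$. Let $x=\sum_jx_j$, and let $b_l$ be the sum of the $x_j$ placed after term $l$. By Equation (1), the $Z_0$ component of $V$ is

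$$v=\sum_ly_l\Big(\sum_{j<l}\frac{x_j^2+2x_jb_j}{6}-\frac{b_l^2}3\Big)=\frac16\sum_ly_l\,(x^2-3b_l^2). \tag{4}$$

Thus $\|V\|\ge|v|$ for every basis state.

### A. Sorted Orderings

Each set has $M+o(M)$ coefficients of each sign. List the X-set with its positive terms first. List the Z-set with half of its negative terms first, then the positive terms, then the rest. Interleave the two lists, and choose magnitudes that decrease strictly along the result.

Greedy coloring recovers the two sets. The magnitude, depleteGroups and equaliseGroups orderings then all alternate between the sets in descending magnitude. On the state where every $\zeta_j=1$, we have $x=o(M)$, and the $r$th Z-term has $b=-\min(r,2M-r)+o(M)$. Therefore

$$|v|=\int_{M/2}^Mr^2\,dr-\int_0^{M/2}r^2\,dr+o(M^3)=\big(\tfrac14+o(1)\big)M^3 .$$

This matches Equation (2), so these orderings are within a constant factor of the worst possible.

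### B. Arbitrary Orderings

Within one copy, any real coefficients $a_j$ satisfy Littlewood's inequality

$$\sum_j|a_j|\le C\sqrt{M/w}\,\max\Big|\sum_ja_j\zeta_j\Big| .$$

To see this, set registers $2,\dots,s$ at random and choose the first register optimally. The maximum is then at least $\sum_{i=1}^w\mathbb E|f_i|$, where each $f_i$ is a polynomial of degree $s-1$ with $M/w$ coefficients. Hypercontractivity gives $(\mathbb Ef_i^2)^{1/2}\le C\,\mathbb E|f_i|$ [22], and Cauchy–Schwarz completes the bound.

By the Hahn–Banach theorem, each subset $J$ of a copy's terms therefore has a signed measure $\mu_J$ on basis states with the following properties. Its total variation is at most $C\sqrt{M/w}$. It integrates $c_j\zeta_j$ to one for $j\in J$, and to zero for the other terms of the copy. Every $\zeta_j$ is odd under flipping the first register, so we may take $\mu_J$ to be odd as well.

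Now scan any ordering until $\lfloor M/3\rfloor$ terms from one of copies 1, 2 and 3 have appeared. Keep those terms, drop that copy, and continue with fresh counts. This gives subsets $J_1,J_2,J_3$ of the three copies, each of size $\lfloor M/3\rfloor$, lying in disjoint intervals of the ordering.

Integrate Equation (4) against $\mu_{J_1}\otimes\mu_{J_2}\otimes\mu_{J_3}$, holding copy 4 fixed. Only the products $x_jx_{j'}y_l$ indexed by $J_1\times J_2\times J_3$ survive. Their relative order is constant, so they share one coefficient, either $1/3$ or $-2/3$. Hence $\lfloor M/3\rfloor^3\le C(M/w)^{3/2}\max|v|$, and $\|V\|=\Omega((wM)^{3/2})$. We have shown the following.

**Theorem 1.** *For each $k\ge3$ there is a family of $k$-local Hamiltonians, with $\|H\|$ and $\sqrt n\,\sigma$ both $O(n^{k/2})$, on which the magnitude, depleteGroups and equaliseGroups orderings have $\|V\|=\Theta(n^{3k-3})$. On the same family, every ordering has $\|V\|=\Omega(n^{3k/2})$.*

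The sorted orderings fail because their partial sums are much larger than $H$ itself. We next show that keeping the partial sums balanced suffices for any Hamiltonian.

## IV. A General Ordering Strategy

### A. Methods

Set $L=\lceil2\log_2m\rceil$ and $K=L+p+1$. Let $\mathcal V_g$ be the span of the nested commutators of at most $g$ terms, including the terms themselves. The *rate* of an operator $A$ is the seminorm

$$\kappa(A)=\sup\{\|[A,O]\|:\ O\in\mathcal V_K,\ \|O\|\le1\}\le2\|A\| .$$

Place the terms, in order, into distinct slots of a row of $2^L$ slots. Unused slots hold zero, and the placement serves only for the analysis. At depth $d=0,\dots,L$, divide the row into $2^d$ equal consecutive *blocks*. Let $A_v$ be the sum of the terms in block $v$. Its deviation from an even share of $H$ is $D_v=A_v-2^{-d}H$. The *discrepancy* of the placement in a seminorm $\nu$ is

$$\operatorname{disc}_\nu=\max_d\Big(\sum_{v\text{ at depth }d}\nu(D_v)^2\Big)^{1/2}.$$

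The *shuffled* ordering is one uniformly random permutation, used in every stage of every step. It takes $O(m)$ operations to generate, compared with $O(m^4)$ for the greedy scheme of Ref. [5].

### B. Results—Error of a Balanced Ordering

In this subsection the terms are arbitrary Hermitian operators. Fix a placement and positive numbers

$$\Delta\ge\operatorname{disc}_{\|\cdot\|},\qquad\Lambda\ge\kappa(H)+\operatorname{disc}_\kappa . \tag{5}$$

As in Refs. [9, 13], we expand the generator of the formula to high order. For the product $U(t)$ over an initial segment of the formula, let $W=itU'U^\dagger$. Appending slot $v$ with coefficient $\alpha$ maps $W$ to $\Phi_v(\alpha t)W+\alpha tA_v$, where $\Phi_v(t)=e^{-it\operatorname{ad}A_v}$. For the complete formula, Duhamel's principle gives

$$\|S(t)-e^{-itH}\|\le\int_0^t\|W(s)-sH\|\,\frac{ds}s . \tag{6}$$

*Separating the ideal evolution.* Represent $W=cH+O$ by a triple $x=(a,c,O)$, with norm $\|x\|=|a|\Delta/\Lambda+|c|\Delta+\|O\|$. For each slot, define the linear map

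$$F_v(t)(a,c,O)=\big(a,\ c+2^{-L}ta,\ \Phi_v(t)O+c(\Phi_v(t)-1)H+taD_v\big).$$

This sends $cH+O$ to $\Phi_v(t)(cH+O)+taA_v$. Starting from $(1,0,0)$, the maps $F_v(\alpha t)$ therefore reproduce $W$, and the complete formula ends at $(1,t,W-tH)$.

Let $\mathcal X_0=\{(a,0,0)\}$ and $\mathcal X_g=\mathbb C^2\oplus\mathcal V_g$ for $g\ge1$. A superscript $(b)$ denotes the coefficient of $t^b$. Each $F_v^{(b)}$ maps $\mathcal X_g$ into $\mathcal X_{g+b}$. On power series with this property,

$$\|F\|_\rho=\sum_{b=0}^K\rho^b\,\big\|F^{(b)}|_{\mathcal X_{K-b}}\big\|$$

is a submultiplicative seminorm. It does not increase when $t$ is replaced by $\alpha t$.

For a block $v$ at depth $d$, let $F_v$ be the product of its slot maps in the direction of the stage. Since $[A_v,H]=[D_v,H]$, its linear coefficient is

$$F_v^{(1)}x=\big(0,\ 2^{-d}a,\ -i[A_v,O]-ic[D_v,H]+aD_v\big).$$

Put $y_v=2^{-d}\Lambda+\Lambda\|D_v\|/\Delta+\kappa(D_v)$. We have $\kappa(A_v)\le y_v$ and $\|[D_v,H]\|\le\Lambda\|D_v\|$. It follows that $F_v^{(1)}$ has norm at most $y_v$ on $\mathcal X_{K-1}$, and that

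$$\|(\operatorname{ad}A_v)^b(cH+O)\|\le y_v^b\|x\|\qquad(x\in\mathcal X_{K-b},\ b\ge1). \tag{7}$$

By Equation (5), $(\sum_vy_v^2)^{1/2}\le3\Lambda$ at every depth.

*Combining blocks.* Choose $\eta=1/(2L+2)$ and $\rho=\eta/(3\Lambda)$, so that $\sum_v(\rho y_v)^2\le\eta^2$ at every depth. Let $f_v=\|F_v-1-tF_v^{(1)}\|_\rho$, and let $\Sigma_d$ be the sum of the $f_v$ at depth $d$. For a single slot, Equation (7) gives $f_v\le e^{\rho y_v}-1-\rho y_v\le(\rho y_v)^2$. Hence $\Sigma_L\le\eta^2$.

If $v$ has halves $v'$ and $v''$, expanding $F_v=F_{v''}F_{v'}$ gives

$$f_v\le f_{v'}+f_{v''}+(\rho y_{v'}+f_{v'})(\rho y_{v''}+f_{v''}).$$

Bound each product by half the sum of the squares of its factors. Summing over $v$ then yields

$$\Sigma_d\le\Sigma_{d+1}+\tfrac12(\eta+\Sigma_{d+1})^2 .$$

By downward induction, $\Sigma_d\le(2(L-d)+1)\eta^2\le\eta$. Every block therefore has $\|F_v\|_\rho\le1+2\eta$.

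An initial segment of a stage is a union of at most $L$ blocks, so its seminorm is at most $(1+2\eta)^L\le e$. After any initial segment of the whole formula, the triple thus has $x^{(g)}\in\mathcal X_g$ and

$$\sum_{g=0}^K\rho^g\|x^{(g)}\|\le\beta,\qquad\beta=e^\Upsilon\Delta/\Lambda . \tag{8}$$

*The remainder.* Let $z=t/\rho\le1/2$, and consider the difference between $W$ and its Taylor polynomial of degree $K-1$. Appending a slot conjugates this remainder by a unitary. It also adds, for each $1\le g<K$, the quantity $t^g$ times the order-$(K-g)$ Taylor remainder of $\Phi_v(\alpha t)W^{(g)}$. By Taylor's theorem, Equations (7) and (8), and $\rho y_v\le1$, the added part has norm at most

$$t^K\sum_{g=1}^{K-1}y_v^{K-g}\|x^{(g)}\|\le\beta z^K .$$

There are $\Upsilon2^L$ slots, so the final remainder is at most $\Upsilon2^L\beta z^K\le\Upsilon\beta z^{p+1}$.

The order condition implies $W-tH=O(t^{p+1})$. By Equation (8), the terms of degrees $p+1,\dots,K-1$ contribute at most $\beta z^{p+1}$. Hence $\|W-tH\|\le(\Upsilon+1)\beta z^{p+1}$. Inserting this in Equation (6) gives a deterministic guarantee.

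**Theorem 2.** *If some placement of an ordering satisfies Equation (5), then for $0\le t\le1/(12(L+1)\Lambda)$,*

$$\|S(t)-e^{-itH}\|\le\Upsilon e^\Upsilon\,(6L+6)^{p+1}\,\Delta\,\Lambda^p\,t^{p+1}.$$

### C. Statistics of Shuffled Blocks

Let $\chi_j$ be independent Bernoulli variables of mean $\theta$. Suppose that a seminorm satisfies

$$\mathbb E\,\nu\Big(\sum_j\epsilon_j\chi_jH_j\Big)^2\le\theta B_\nu^2\qquad\text{for all }0<\theta\le1. \tag{9}$$

Letting $\theta\to0$ shows that $\sum_j\nu(H_j)^2\le B_\nu^2$.

Assign each term to an independent uniformly random slot, and let $Z_d=(\sum_v\nu(D_v)^2)^{1/2}$ at depth $d$. Each $D_v$ is distributed as $\sum_j(\chi_j-\theta)H_j$ with $\theta=2^{-d}$. Symmetrization therefore gives $\mathbb EZ_d\le2B_\nu$. Moving term $j$ changes $Z_d$ by at most $\sqrt2\,\nu(H_j)$. By McDiarmid's inequality, $Z_d>(2+\tau)B_\nu$ has probability at most $e^{-\tau^2}$.

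Since $2^L\ge m^2$, the slots are distinct with probability at least $1/2$. Conditioned on this event, the induced ordering is uniformly random. Take a union bound over the $L$ nonzero depths and over $\nu\in\{\|\cdot\|,\kappa\}$. With probability at least $1-\delta$, the shuffled ordering then has a placement for which both seminorms satisfy

$$\operatorname{disc}_\nu\le\big(2+\sqrt{\ln(4L/\delta)}\big)B_\nu . \tag{10}$$

For a Pauli Hamiltonian, the Khintchine inequality gives Equation (9) with $B_{\|\cdot\|}=C\sqrt n\,\sigma$. We may always take $B_\kappa=2B_{\|\cdot\|}$. For a $k$-local Hamiltonian, Appendix A shows that we may instead take

$$B_\kappa=CK^k\sqrt{n\log(2n)}\;\sigma_{\rm loc}. \tag{11}$$

Substituting these values into Theorem 2 proves the main result.

**Theorem 3.** *Let $H$ be any Pauli Hamiltonian, and set $\Lambda_0=\|H\|+\sqrt n\,\sigma$. If $H$ is $k$-local, one may instead set $\Lambda_0=\kappa(H)+\sqrt n\,\sigma_{\rm loc}$. With probability at least $1-\delta$, the shuffled ordering satisfies*

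$$\|S(t)-e^{-itH}\|=\tilde O\big(\sqrt n\,\sigma\,\Lambda_0^p\,t^{p+1}\big) \tag{12}$$

*for all $0\le t\le1/\tilde O(\Lambda_0)$. Error $\varepsilon$ at time $T$ is therefore reached with Trotter number*

$$N_T=\Big\lceil\tilde O\Big(\Lambda_0T\big[1+(\sqrt n\,\sigma T/\varepsilon)^{1/p}\big]\Big)\Big\rceil .$$

### D. Comparison with Other Strategies

On the model of Section III, Theorem 3 gives $\|V\|=\tilde O(n^{3k/2})$. By Theorem 1, this is optimal among all orderings up to logarithms. For $k=4$ it is smaller than the value for the three sorted orderings by a factor $n^3$, again up to logarithms. In particular, at second order no ordering strategy can improve Equation (12) by a power of $n$ for all Hamiltonians.

Since $\sigma\le\|H\|$, every Pauli Hamiltonian can be simulated with

$$\tilde O\big(m\,(\sqrt n\,\|H\|T)^{1+1/p}\varepsilon^{-1/p}\big)$$

Pauli rotations and no ancillas, provided $\|H\|T\ge1\ge\varepsilon$. Qubitization of the same term list [23] applies on the order of $m\lambda T$ terms, and $\lambda$ can be as large as $\sqrt m\,\|H\|$.

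For local Hamiltonians, Appendix A shows that $\kappa(H)=\tilde O(\lambda_{\rm loc})$. It also shows that random coefficient signs give $\mathbb E\,\kappa(H)=\tilde O(\sqrt n\,\sigma_{\rm loc})$. In that special case, Theorem 3 reproduces the high-order scaling of Ref. [13]. We now show that a small rate also follows from the Coulomb interaction, with no randomness in the coefficients.

## V. Molecular Hamiltonians

Let $\phi_1,\dots,\phi_N$ be orthonormal spin-orbitals, so that $n=N$. For a matrix $b$, write $\hat b=\sum b_{qr}a_q^\dagger a_r$. With spin sums implicit, the Hamiltonian is

$$H=\hat h+\frac12\sum_{qrsu}(qr|su)\,a_q^\dagger a_s^\dagger a_ua_r,\qquad(qr|su)=\iint\frac{\bar\phi_q\phi_r(x)\,\bar\phi_s\phi_u(y)}{|x-y|}\,dx\,dy .$$

Let $\varrho=\sum_q|\phi_q|^2$ be the total orbital density, and define

$$Q=\sup_x\int\frac{\varrho(y)}{|x-y|^2}\,dy,\qquad\omega=\|h\|+\sqrt{NQ}.$$

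Both quantities are unchanged by orbital rotations. The Coulomb and exchange matrices $J_{qr}=\sum_s(qr|ss)$ and $J'_{qr}=\sum_s(qs|sr)$ satisfy the usual inequality $0\le J'\le J$. By Cauchy–Schwarz, $\|J\|\le\sqrt{NQ}$.

The Pauli terms of $H$ are quadratic and quartic Majorana monomials; the constant term only contributes a phase. Every $O\in\mathcal V_K$ is an even polynomial of degree at most $\ell=4K$ in the Majorana operators $\gamma_a$. Rotating modes preserves this degree. Let $b$ be Hermitian, and let $A=\sum_{a<a'}\mathsf a_{aa'}\,i\gamma_a\gamma_{a'}$ with $\mathsf a$ real and antisymmetric. Passing to normal modes and using Equation (3) gives

$$\|[\hat b,O]\|\le\ell\|b\|\|O\|,\qquad\kappa(A)\le2\ell\|\mathsf a\|,\qquad\|A\|\le N\|\mathsf a\|. \tag{13}$$

### A. Rate of the Coulomb Hamiltonian

Write $H=\hat h-\frac12\hat J'+H_C$, where $H_C=\frac12\sum(qr|su)a_q^\dagger a_ra_s^\dagger a_u$. The one-body part has rate at most $\ell\omega$.

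For each point $y$, let $n_y$ be the matrix with entries $\bar\phi_q\phi_r(y)$, and let $U_y$ be the matrix of the potential $1/|x-y|$. Since $n_y$ is positive with trace $\varrho(y)$, we have $0\le\hat n_y\le\varrho(y)$. The symmetry $(qr|su)=(su|qr)$ gives

$$[H_C,O]=\frac12\int\big(\hat n_y[\hat U_y,O]+[\hat U_y,O]\hat n_y\big)\,dy .$$

By the operator Cauchy–Schwarz inequality and $\int\varrho=N$,

$$\Big\|\int\hat n_y[\hat U_y,O]\,dy\Big\|^2\le N\,\Big\|\int\varrho(y)\,[\hat U_y,O]^\dagger[\hat U_y,O]\,dy\Big\|. \tag{14}$$

The spectral theorem on the real space of Hermitian matrices gives $\int\varrho\,U_y\otimes U_y\,dy=\sum_\mu b_\mu\otimes b_\mu$ for finitely many Hermitian $b_\mu$. Let $b=\sum_\mu\epsilon_\mu b_\mu$. The integral on the right of Equation (14) equals $\mathbb E\,[\hat b,O]^\dagger[\hat b,O]$, whose norm is at most $\ell^2\,\mathbb E\|b\|^2\,\|O\|^2$.

The matrix $U_y^2$ is bounded above by the matrix of $1/|x-y|^2$. Hence $\sum_\mu b_\mu^2=\int\varrho\,U_y^2\,dy\le Q$, and the Khintchine inequality gives $\mathbb E\|b\|^2\le CQ\log(2N)$. The second half of $[H_C,O]$ is bounded in the same way after taking adjoints. Therefore

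$$\kappa(H)=\tilde O(\omega). \tag{15}$$

### B. The Bundled Shuffle

We shuffle the quartic terms individually. Each of their coefficients is a bounded combination of at most 24 integrals, indexed by the orbitals of that term. Each integral contributes to at most 16 terms. Bessel's inequality gives

$$\sum_{qsu}|(qr|su)|^2\le\iint\frac{|\phi_r(x)|^2\varrho(y)}{|x-y|^2}\,dx\,dy\le Q,$$

and the same holds with any other index fixed. The quartic terms therefore have $\sigma_{\rm loc}^2=O(Q)$ and $\sigma^2=O(NQ)$. They satisfy Equation (9) with $B_\kappa=\tilde O(\omega)$ and $B_{\|\cdot\|}=O(\sqrt N\omega)$.

The quadratic terms are first collected into commuting bundles, using magnitude and coloring as in Ref. [5]. By Wick's theorem, their sum is the one-body operator of $h+(J-J')/2$, up to a constant. Its Majorana matrix has $\|\mathsf a\|\le\omega$, so every row has 2-norm at most $\omega$.

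Regard these terms as edges on $2N$ vertices, and let $g_0=\lceil\log_4N\rceil$. For $0\le g<g_0$, class $g$ contains the edges with $2^{-g-1}\omega<|\mathsf a_{aa'}|\le2^{-g}\omega$. Class $g_0$ contains the rest. Every class $g$ has maximum degree at most $4^{g+1}$, so greedy edge coloring splits it into at most $2\cdot4^{g+1}$ matchings.

Each matching is a *bundle*. Its terms commute, so applying them consecutively implements the exponential of their sum exactly. A bundle in class $g$ has a Majorana matrix $\mathsf m_c$ of norm at most $2^{-g}\omega$. Hence

$$\sum_c\|\mathsf m_c\|^2\le8(g_0+1)\,\omega^2 .$$

The *bundled shuffle* is a uniformly random permutation of the bundles and the quartic terms. It is still an ordering of the original Pauli terms.

Apply the Khintchine inequality to the $2N\times2N$ matrices $\mathsf m_c$, and use Equation (13). The bundles then satisfy Equation (9) with $B_\kappa=\tilde O(\omega)$ and $B_{\|\cdot\|}=\tilde O(N\omega)$. The values of $B_\nu$ for the two families add. Equations (10) and (15) now allow $\Lambda=\tilde O(\omega)$ and $\Delta=\tilde O(N\omega)$ in Theorem 2.

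**Theorem 4.** *In any orthonormal orbital basis, with probability at least $1-\delta$, the bundled shuffle satisfies*

$$\|S(t)-e^{-itH}\|=\tilde O\big(N(\omega t)^{p+1}\big)\qquad\text{for all }0\le t\le1/\tilde O(\omega).$$

### C. Scaling with Molecular Size

From the same information, Cauchy–Schwarz gives $\lambda_{\rm loc}=O(N\omega)$ and $\lambda=O(N^2\omega)$. Equation (2) then yields $O(N(N\omega t)^{p+1})$. Up to logarithms, Theorem 4 lowers this bound by a factor $N^{p+1}$.

If $\varrho\le\varrho_0$, splitting the integral for $Q$ at radius $(N/\varrho_0)^{1/3}$ gives $Q\le(4\pi+1)\varrho_0^{2/3}N^{1/3}$. Consider a family with $\varrho_0=O(1)$ and $\|h\|=O(N^{2/3})$, which models growing molecules with a fixed basis per atom. Then $\omega=O(N^{2/3})$, and the guarantees compare as follows.

| | Equation (2), any ordering | Bundled shuffle |
|---|---|---|
| Norm of the error operator $V$ | $O(N^6)$ | $\tilde O(N^3)$ |
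| $N_T$ at fixed $T$ and $\varepsilon$ | $O(N^{5/3+8/(3p)})$ | $\tilde O(N^{2/3+5/(3p)})$ |

The 1-norm estimates used here are attained whenever a quartic weight $\sigma^2=\Theta(N^{4/3})$ is spread evenly over $\Theta(N^4)$ terms.

## VI. Discussion and Conclusions

We have shown that the discrepancy of an ordering controls its Trotter error at every formula order. A single shuffle makes the discrepancy small, which gives worst-case bounds with no 1-norm in them. On a bipartite model, the shuffle is optimal up to logarithms and polynomially better than the sorted orderings of Ref. [5]. Equation (2) continues to hold for the shuffle, so the smaller of the two bounds can always be used.

These results are asymptotic, and the logarithmic factors are substantial. They do not imply that shuffling is best for small systems, where sorted or structured orderings often beat random ones numerically [6, 7]. The lower bound concerns a model Hamiltonian at second order. Shuffling also gives up the gate cancellations of a lexicographic ordering [3].

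The molecular result concerns the Trotter number in a given basis. Where the basis may be changed, diagonal interactions [24] or localized orbitals [25] reduce both the 1-norms and the cost of each step. We do not claim a lower total gate count than those methods.

Theorem 2 applies to any ordering, so discrepancy is a possible objective for future ordering heuristics. It remains open whether an ordering as balanced as the shuffle can be found deterministically in polynomial time.

## Appendix A: Rates of Local Operators

Say that an operator has *degree* at most $\ell$ if it is a combination of Pauli strings that each anticommute with at most $\ell$ generators. The only property of $\mathcal V_K$ used below is that its elements have degree at most $kK$. This also holds for the bundled terms of Section V.

### 1. A Square-Function Bound

Let $\Pi_aO=(O-G_aOG_a)/2$ and $\Pi_R=\prod_{a\in R}\Pi_a$, and write $|Y|^2=Y^\dagger Y$. We claim that operators $O_\mu$ of degree at most $\ell$ satisfy

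$$\Big\|\sum_\mu\sum_{|R|=s}|\Pi_RO_\mu|^2\Big\|\le\ell^{2s}\Big\|\sum_\mu|O_\mu|^2\Big\|. \tag{A1}$$

The operators $\Xi_a=G_a\otimes G_a\otimes1$ commute with one another. Let $\mathbf O=\sum_\mu O_\mu\otimes1\otimes|\mu\rangle\langle1|$, so that $\|\mathbf O\|^2=\|\sum_\mu|O_\mu|^2\|$. Let $F_i=\sum_a\epsilon^i_a\Xi_a$ with independent signs. Since $[\Xi_a,\mathbf O]=2\Xi_a\Pi_a\mathbf O$,

$$Y=[F_1,\dots[F_s,\mathbf O]\dots]=2^s\sum_{a_1,\dots,a_s}\epsilon^1_{a_1}\cdots\epsilon^s_{a_s}\,\Xi_{a_1}\cdots\Xi_{a_s}\Pi_{a_1}\cdots\Pi_{a_s}\mathbf O .$$

Multiplying by a $\Xi_a$ does not change which of these involutions an operator commutes with. Applying Equation (3) $s$ times thus gives $\|Y\|\le(2\ell)^s\|\mathbf O\|$. Averaging over the signs gives $\mathbb E|Y|^2\ge4^s\sum_{|R|=s}|\Pi_R\mathbf O|^2$, which proves Equation (A1).

For $A=\sum_j\xi_jH_j$ with real $\xi_j$, define

$$A_R=\sum_{j:\,R\subseteq I_j}\xi_jH_j,\qquad\Gamma(A)=\Big\|\sum_{R\ne\emptyset}A_R^2\Big\|^{1/2}.$$

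This is a seminorm. A related sum of squares was used in Ref. [26] to bound fermionic ground state energies. Conjugation by a term factors over its generators:

$$P_jOP_j=\prod_{a\in I_j}(1-2\Pi_a)O=\sum_{R\subseteq I_j}(-2)^{|R|}\Pi_RO. \tag{A2}$$

Since $[P_j,O]=P_j(O-P_jOP_j)$, we obtain $[A,O]=-\sum_{1\le|R|\le k}(-2)^{|R|}A_R\Pi_RO$. The operator Cauchy–Schwarz inequality and Equation (A1) then give

$$\kappa(A)\le2(2kK)^k\,\Gamma(A). \tag{A3}$$

### 2. Random Signs

Let $A=\sum_j\epsilon_jH_j$. We use a self-bounding argument of the kind introduced by Rudelson [27]. The part of $\sum_RA_R^2$ that is diagonal in the signs has norm at most $2^k\sigma^2$. Decoupling the rest gives

$$\mathbb E\,\Gamma(A)^2\le2^k\sigma^2+4\,\mathbb E\Big\|\sum_l\epsilon_l'h_lY_lP_l\Big\|,\qquad Y_l=\sum_{\emptyset\ne R\subseteq I_l}A_R .$$

Condition on $A$. We bound the two Khintchine variances using $(\sum_{i=1}^rX_i)^2\le r\sum_iX_i^2$ for Hermitian $X_i$. The terms containing a given nonempty $R$ have total squared weight at most $\sigma_{\rm loc}^2$, so

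$$\sum_lh_l^2Y_l^2\le2^k\sigma_{\rm loc}^2\sum_{R\ne\emptyset}A_R^2 .$$

Expanding $P_lY_lP_l$ by Equation (A2) gives, in the same way,

$$\sum_lh_l^2(P_lY_lP_l)^2\le16^k\sigma_{\rm loc}^2\sum_{R\ne\emptyset}\sum_{|R'|\le k}(\Pi_{R'}A_R)^2 .$$

By Equation (A1) with $\ell=k$, both variances have norm at most $C\sigma_{\rm loc}^2\Gamma(A)^2$. Hence $\mathbb E\,\Gamma^2\le2^k\sigma^2+C\sqrt n\,\sigma_{\rm loc}(\mathbb E\,\Gamma^2)^{1/2}$. Solving this inequality and using $\sigma^2\le2n\sigma_{\rm loc}^2$ gives

$$\mathbb E\,\Gamma\Big(\sum_j\epsilon_jH_j\Big)^2\le Cn\sigma_{\rm loc}^2. \tag{A4}$$

With Equation (A3), this also proves the statement about random signs in Section IV D.

### 3. Random Subsets

Let $A=\sum_j\epsilon_j\chi_jH_j$ as in Equation (9). Call term $j$ *light* if $h_j^2\le\theta\sigma_{\rm loc}^2$, and *heavy* otherwise.

For each generator, let $X_a$ be the sum of $\chi_jh_j^2/(\theta\sigma_{\rm loc}^2)$ over the light terms containing it. The summands are independent and lie in $[0,1]$, and $\mathbb EX_a\le1$. Hence $\mathbb Ee^{X_a}\le e^{e-1}$ and $\mathbb E\max_aX_a\le\ln(2n)+2$. Applying Equation (A4) conditionally on the $\chi_j$ gives

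$$\mathbb E\,\Gamma(A_{\rm light})^2\le C\theta n\log(2n)\,\sigma_{\rm loc}^2 .$$

Each generator belongs to at most $1/\theta$ heavy terms. In the following, the inner sums run over heavy terms with $R\subseteq I_j$. The triangle inequality and Cauchy–Schwarz give

$$\mathbb E\,\Gamma(A_{\rm heavy})^2\le\sum_{R\ne\emptyset}\Big(\theta\sum_jh_j^2+\theta^2\Big(\sum_j|h_j|\Big)^2\Big)\le2^{k+1}\theta\sigma^2 .$$

Adding the two parts and using Equation (A3) proves Equation (11).

### 4. Comparison with the Local 1-Norm

The following bound is due to Kuwahara for qubits [28]. We adapt his reduction to commuting Hamiltonians to our definition of locality. Say that two terms conflict if they anticommute or share a generator. The terms conflicting with a given term, including itself, have total weight at most $2k\lambda_{\rm loc}$.

Give term $j$ an independent exponential clock of rate $|h_j|$, and select it if it rings first among its conflicts. This has probability $\pi_j\ge|h_j|/(2k\lambda_{\rm loc})$. The sum $F$ of $H_j/\pi_j$ over the selected terms has mean $H$. Its terms commute and have disjoint sets of generators, so a string of degree $\ell$ anticommutes with at most $\ell$ of them. Applying Equation (3) to $F$ and averaging gives $\kappa(H)\le4k^2K\lambda_{\rm loc}$.
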